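\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\td}{\mathrm{td}}

\begin{document}
\title[Chern numbers of subvarieties of abelian varieties]{Chern numbers of subvarieties of abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Abelian variety, Chern number, generic vanishing, foliation}
\subjclass[2020]{14G17, 14K12, 14C17, 14F17}

\begin{abstract}
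Green and Lazarsfeld proved that $\chi(X,\omega_X)\ge0$ for a complex projective manifold $X$ of maximal Albanese dimension. We show that this is false in every characteristic $p>0$ and every dimension $n\ge3$. For $n\ge4$ it is false even for smooth subvarieties of any given abelian variety of dimension at least $2n+1$. More generally, we determine all the linear inequalities satisfied by the Chern numbers of such subvarieties: they are exactly those that hold for all globally generated vector bundles. The examples are obtained from purely inseparable quotients of abelian varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$, and $\omega_X$ its canonical bundle. One says that $X$ has \emph{maximal Albanese dimension} if some morphism from $X$ to an abelian variety is generically finite onto its image. When $k=\mathbb{C}$, the generic vanishing theorem of Green and Lazarsfeld \cite{G-L} implies that such an $X$ satisfies
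\begin{equation}\label{eq:GL}
\chi(X,\omega_X)\ge0.
\end{equation}
Koll\'ar \cite[18.12.1]{Ko} conjectured the same inequality for all complex projective manifolds with generically large fundamental group.

If $\mathrm{char}(k)=p>0$, generic vanishing itself can fail, as was shown by Hacon and Kov\'acs \cite{H-K} and, for surfaces, by Filipazzi \cite{Fi}. Hacon and Patakfalvi \cite{H-P} found a substitute, valid up to Frobenius nilpotence, which recovers several of the classical applications. The inequality (\ref{eq:GL}) remains true for curves and surfaces, and Baudin \cite{Ba} proved it in all dimensions when $X$ is weakly ordinary, that is, when Frobenius is bijective on every $H^i(X,\cO_X)$. To our knowledge it has been open whether it holds in general. We answer this question in the negative, with two constructions.

The first construction produces smooth subvarieties of a given abelian variety $A$. The cotangent bundle of such a subvariety is globally generated, so every Schur polynomial in its Chern classes has non-negative degree. Over $\mathbb{C}$ there are further constraints, among them (\ref{eq:GL}) and the Miyaoka--Yau inequality. In characteristic $p$ there are none. Let $A$ be \emph{any} abelian variety over $k$, for instance a simple and ordinary one. We prove:
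\begin{itemize}
\item If $\dim A\ge2n+1$, the Chern numbers of any globally generated vector bundle on any smooth projective $n$-fold are, up to scaling, a limit of Chern numbers of cotangent bundles of smooth subvarieties of $A$.
\item Consequently, a homogeneous linear inequality in Chern numbers holds for all smooth $n$-dimensional subvarieties of such an $A$ if and only if it is a non-negative combination of the Schur inequalities.
\item For $n\ge4$, such an $A$ contains smooth $n$-folds $X$ with $\chi(X,\omega_X)<0$. For $n\le3$ it does not.
\item If $\dim A\ge4$, then $A$ has finite separable covers $X$, with $X$ smooth and $\chi(X,\omega_X)<0$.
\end{itemize}
All these varieties have large \'etale fundamental group, so the analogue of Koll\'ar's conjecture also fails in characteristic $p$.

The proof goes as follows. To a globally generated bundle $\cE$ on $Y$ and a power $q$ of $p$ we attach an abelian scheme $\cA\to Y$, the quotient of a constant abelian scheme by a moving infinitesimal subgroup. The class of its cotangent bundle contains the Frobenius pull-back $\cE^{(q)}$. On the other hand, its dimension is $O(\log q)$, and it has a very ample line bundle whose component along $Y$ \emph{does not depend on $q$}. On a complete intersection in $\cA\times A$, the contribution of $\cE^{(q)}$ to the Chern numbers therefore dominates all the others. For $q=p$, abelian schemes of this kind were introduced by Moret-Bailly \cite{MB} over $\PP^1$, and studied by R\"ossler and Schr\"oer \cite{R-S} over $\PP^n$. The use of Frobenius pull-backs to inflate Chern numbers goes back to Parshin and Szpiro; see \cite{Sz}.

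The second construction deals with dimension three. We divide the cube of a supersingular elliptic curve by a $p$-closed foliation of rank one, which depends on a very ample line bundle $L$. Near its singular points the foliation is modelled on the vector field $\sum x_i^p\,\partial/\partial x_i$ used by Hirokado \cite{Hi}.
\begin{itemize}
\item The quotient has a smooth projective model $X$, of maximal Albanese dimension, with $\chi(X,\omega_X)=-p(p-1)(p+2)L^3/12$.
\end{itemize}
Thus, for every $p$, the inequality (\ref{eq:GL}) holds for all $n$-folds of maximal Albanese dimension if and only if $n\le2$.

Section 2 collects the tools. The two constructions are carried out in Sections 3 and 4, which are independent of each other.

\subsubsection{Notation}
\begin{itemize}
\item From now on $k$ is algebraically closed of characteristic $p>0$. Varieties are irreducible and defined over $k$.
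\item We write $q=p^e$, with $e\ge1$. If $\cE$ is a vector bundle, $\cE^{(q)}$ is its pull-back by the $e$-th power of the absolute Frobenius, so that $c_i(\cE^{(q)})=q^ic_i(\cE)$.
\item $\PP(\cW)$ is the bundle of rank one quotients of $\cW$.
\item $[\cE]$ is the class of $\cE$ in the Grothendieck group. We often omit pull-backs from the notation for bundles and cycle classes.
\item Torsors and quotients of group schemes are taken in the fppf topology.
\end{itemize}

\section{Generalities on Chern numbers and inseparable quotients}

\subsection{Chern numbers}

Let $\Lambda_n$ be the space of real polynomials in $c_1,\dots,c_n$ that are homogeneous of degree $n$, where $\deg c_i=i$. For $P\in\Lambda_n$ and a vector bundle $\cE$ on a smooth projective $n$-fold $Y$, put
\[
P[\cE]=\int_YP(c_1(\cE),\dots,c_n(\cE)).
\]
The Schur polynomials $s_\lambda=\det(c_{\lambda_i+j-i})$, for $\lambda$ a partition of $n$, form a basis of $\Lambda_n$. We call $P$ \emph{Schur positive} if its coordinates in this basis are non-negative. The following lemma is standard; compare \cite{F-L}.

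\begin{lem}\label{lem:schur}
The polynomial $P\in\Lambda_n$ is Schur positive if and only if $P[\cE]\ge0$ for every globally generated bundle $\cE$ on every smooth projective $n$-fold.
\end{lem}

\begin{proof}
For the inequalities $s_\lambda[\cE]\ge0$ see \cite[Example 12.1.7]{Fu}. Conversely, on the Grassmannian of rank $n$ quotients of $k^{2n}$, the $s_\lambda$ of the universal quotient bundle are the Schubert classes of codimension $n$. Fix $\mu$, and let $Y$ be a Bott--Samelson resolution of the $n$-dimensional Schubert variety dual to $s_\mu$. The pull-back $\cE$ of the universal quotient to $Y$ has $s_\lambda[\cE]=\delta_{\lambda\mu}$, so $P[\cE]$ is the coefficient of $s_\mu$ in $P$.
\end{proof}

Let $\td_n\in\Lambda_n$ be the Todd polynomial. By Serre duality and Riemann--Roch, a smooth projective $n$-fold $X$ satisfies
\begin{equation}\label{eq:todd}
\chi(X,\omega_X)=(-1)^n\chi(X,\cO_X)=\td_n[\Omega_X].
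\end{equation}

\subsection{Frobenius kernels of vector bundles}

We regard a vector bundle $\cS$ on a variety as a commutative group scheme, whose sheaf of sections is $\cS$. The $e$-fold relative Frobenius gives an exact sequence of group schemes
\begin{equation}\label{eq:frob}
0\to\alpha_q(\cS)\to\cS\to\cS^{(q)}\to0,
\end{equation}
which defines $\alpha_q(\cS)$. This is a finite flat group scheme, Zariski locally a power of $\alpha_q=\mathrm{Spec}\,k[x]/(x^q)$. A short exact sequence of vector bundles is locally split, so $\alpha_q(-)$ carries it to a short exact sequence.

The point of the next lemma is that its hypotheses do not involve $q$.

\begin{lem}\label{lem:ample}
Let $\cQ$ be a vector bundle on a projective variety $S$, and $f:T\to S$ a torsor under $\alpha_q(\cQ)$. Let $N$ be a very ample line bundle on $S$ such that $H^1(S,N)=0$ and $\cQ^\vee\otimes N$ is globally generated. Then $f^*N^{2}$ is very ample on $T$.
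\end{lem}

\begin{proof}
Let $T'\to S$ be the $\cQ$-torsor obtained by pushing $T$ out along $\alpha_q(\cQ)\subset\cQ$. The natural map $T\to T'$ is a closed immersion, since it becomes the inclusion $\alpha_q(\cQ)\subset\cQ$ on an fppf cover of $S$. The functions on $T'$ that are affine-linear along the fibers form a vector bundle $\cW$ on $S$, which is an extension
\[
0\to\cO_S\to\cW\to\cQ^\vee\to0.
\]
The scheme $T'$ is the open subset of $\PP(\cW)$ on which the section $1\in\cW$ generates $\cO(1)$. As $T$ is proper, it is a closed subscheme of $\PP(\cW)$, and $\cO(1)|_T$ is trivial.

The bundles $N$ and $\cQ^\vee\otimes N$ are globally generated and $H^1(S,N)=0$, so $\cW\otimes N$ is globally generated. This yields a closed immersion $\PP(\cW)\subset S\times\PP^m$, under which the hyperplane bundle of $\PP^m$ restricts to $\cO(1)\otimes N$. By the Segre embedding, $\cO(1)\otimes N^2$ is very ample on $\PP(\cW)$. Its restriction to $T$ is $f^*N^2$.
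\end{proof}

\subsection{Foliations of rank one}\label{subsec:fol}

Let $S$ be a smooth variety and $\cF$ an invertible saturated subsheaf of its tangent sheaf. Assume that $\cF$ is \emph{$p$-closed}, i.e.\ stable under $v\mapsto v^p$. The functions killed by $\cF$ form the structure sheaf of a normal variety $S/\cF$. The map $\pi:S\to S/\cF$ is finite and purely inseparable of degree $p$, and the relative Frobenius $S\to S^{(p)}$ factors through it. Over the open set where $\cF$ is a sub-bundle, $S/\cF$ is smooth and there is an exact sequence
\begin{equation}\label{eq:ek}
0\to\cF^{-p}\to\pi^*\Omega_{S/\cF}\to\Omega_S\to\cF^{-1}\to0.
\end{equation}
For these facts see \cite{Ek}.

\section{Subvarieties of abelian varieties}

\subsection{The main theorem}

The ambient variety plays no role in the construction, so we allow it to be arbitrary.

\begin{thm}\label{thm:main}
Let $\cE$ be a globally generated vector bundle on a smooth projective variety $Y$ of dimension $n\ge1$. Let $Z$ be a smooth projective variety of dimension $d$, where $d=n$ or $d\ge2n+1$. Then for every $e\ge1$ there exist a smooth projective $n$-fold $X_e$, a morphism $u_e:X_e\to Z$ and an integer $\delta_e>0$, with the following properties.

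(i) The morphism $u_e$ is a closed immersion if $d\ge2n+1$, and is finite and separable if $d=n$.

(ii) For every $P\in\Lambda_n$,
\[
\frac{P[\Omega_{X_e}]}{\delta_e\,p^{en}}=P[\cE]+O\!\left(e^{2n}p^{-e}\right)\qquad(e\to\infty).
\]
\end{thm}

\subsection{An abelian scheme attached to $\cE$}

\subsubsection{Abelian varieties containing $\alpha_q$}

We shall need $\alpha_q$ to sit in an abelian variety whose dimension is much smaller than $q$.

\begin{lem}\label{lem:alpha}
There exists an abelian variety of dimension $e+2$ over $k$ which contains $\alpha_q$ as a subgroup scheme.
\end{lem}

\begin{proof}
Let $h=e+2$, and let $G$ be the formal group of dimension $1$ and height $h$. By Honda--Tate theory there is an abelian variety of dimension $h$ over $\overline{\mathbb{F}}_p$ whose $p$-divisible group is isogenous to $G\times G^\vee$ (see the solution of Manin's problem in \cite[\S1]{Ta}). Dividing by the kernel of such an isogeny, we may assume that its $p$-divisible group is $G\times G^\vee$.

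In a suitable coordinate, the group law of $G$ is congruent to $x+y$ modulo terms of degree $\ge p^h$ \cite{La}. The kernel of the $e$-fold Frobenius on $G$ is $\mathrm{Spec}\,k[x]/(x^q)$. Since $p^h\ge2q$, all monomials of degree $\ge p^h$ vanish in $k[x,y]/(x^q,y^q)$. This kernel is therefore $\alpha_q$.
\end{proof}

\subsubsection{The construction}

Fix $r\ge1$ sections that generate $\cE$, and put $\cS=\cE^\vee$. Dualizing, we get an exact sequence of vector bundles on $Y$,
\[
0\to\cS\to\cO_Y^{\,r}\to\cQ\to0.
\]
Fix also a very ample line bundle $M$ on $Y$ such that $H^1(Y,M)=0$ and $\cQ^\vee\otimes M$ is globally generated. These choices are independent of $e$.

Let $B$ be the $r$-th power of the abelian variety of Lemma \ref{lem:alpha}. It contains $\alpha_q^r$, and its dimension is
\begin{equation}\label{eq:g}
g=r(e+2).
\end{equation}
Write $B_Y=B\times Y$. We have finite flat subgroup schemes
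\[
\alpha_q(\cS)\subset\alpha_q(\cO_Y^{\,r})=\alpha_q^r\times Y\subset B_Y,
\]
and we define
\[
\cA=B_Y/\alpha_q(\cS),\qquad B'=B/\alpha_q^r.
\]
Then $\cA$ is an abelian scheme over $Y$, and the natural map
\[
f:\cA\to B'\times Y
\]
is an isogeny with kernel $\alpha_q(\cQ)$. In particular, $\cA$ is a smooth projective variety of dimension $g+n$.

\begin{lem}\label{lem:A}
(i) In the Grothendieck group of $\cA$,
\[
[\Omega_\cA]=[\cE^{(q)}]-[\cE]+[\Omega_Y]+g[\cO_\cA].
\]

(ii) If $L$ is a very ample line bundle on $B'$, then $f^*(L^2\boxtimes M^2)$ is very ample on~$\cA$.
\end{lem}

\begin{proof}
(i) Let $\mathcal{P}$ be the quotient of $B_Y\times_Y\cS$ by $\alpha_q(\cS)$, embedded anti-diagonally. Using (\ref{eq:frob}), the two projections give exact sequences of smooth group schemes over $Y$,
\[
0\to\cS\to\mathcal{P}\to\cA\to0,\qquad 0\to B_Y\to\mathcal{P}\to\cS^{(q)}\to0.
\]
The kernels being smooth, the sequences of Lie algebras are exact as well. Hence
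\[
[\mathrm{Lie}(\cA/Y)]=[\cS^{(q)}]-[\cS]+g[\cO_Y].
\]
The bundle $\Omega_{\cA/Y}$ is the pull-back of the dual of $\mathrm{Lie}(\cA/Y)$, and (i) follows.

(ii) The map $f$ is a torsor under $\alpha_q(\cQ)$. Put $N=L\boxtimes M$. Then $N$ is very ample and $\cQ^\vee\otimes N$ is globally generated. Since $H^1(B',L)=0$ and $H^1(Y,M)=0$, the K\"unneth formula gives $H^1(N)=0$. Apply Lemma \ref{lem:ample}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix a very ample line bundle $H$ on $Z$, and embed $\cA\times Z$ in projective space by $f^*(L^2\boxtimes M^2)\boxtimes H$. Let $U$ be the vector space of $(g+d)$-tuples $(F_1,\dots,F_{g+d})$ of forms of degree $d$ on this projective space. We let
\[
X=X_e\subset\cA\times Z
\]
be the zero scheme of a general element of $U$, and $u=u_e$ its projection to $Z$. By Bertini's theorem, $X$ is smooth and irreducible of dimension $n$.

\subsubsection{Proof of (i)}

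Suppose that $d\ge2n+1$. The subschemes of length $2$ that lie in some fiber $\cA\times\{z\}$ form a family of dimension $2(g+n)+d$. Vanishing on a given one imposes $2(g+d)$ independent linear conditions on an element of $U$. As
\[
2(g+n)+d<2(g+d),
\]
a general $X$ contains none of them. Every non-empty closed fiber of the proper morphism $u$ is thus a reduced point, so $u$ is a closed immersion.

Suppose that $d=n$, so that the number of forms equals $\dim\cA$. Fix $z\in Z$. If the $F_i$ cut out a set of positive dimension in $\cA\times\{z\}$, then some $F_i$ vanishes on a positive-dimensional component of the set cut out there by $F_1,\dots,F_{i-1}$. This imposes at least $d+1$ conditions on $F_i$, because $d+1$ distinct points impose independent conditions on forms of degree $d$. Since $z$ moves in a variety of dimension $d$, the map $u$ is finite for a general element of $U$. By Bertini's theorem on one fiber $\cA\times\{z\}$, it is \'etale over $z$. Hence it is separable.

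\subsubsection{Intersection numbers on $X$}

The class of each hypersurface $F_i=0$ is
\[
D=\theta+\mu+\zeta,\qquad\theta=2d\,c_1(L),\quad\mu=2d\,c_1(M),\quad\zeta=d\,c_1(H).
\]
Here $\theta$ is a class on $B'$, while $\mu$ and $\zeta$ are classes on $Y$ and $Z$ that do not depend on $e$. Define
\[
\delta=\delta_e=\deg(f)\binom{g+d}{d}\int_{B'}\theta^g\int_Z\zeta^d>0.
\]

\begin{lem}\label{lem:numbers}
Let $y\in\mathrm{CH}^i(Y)$ and $z\in\mathrm{CH}^j(Z)$, and let $a\ge0$ satisfy $i+j+a=n$. Then
\[
\frac1\delta\int_Xy\,z\,\theta^a=g(g-1)\cdots(g-a+1)\cdot\frac{d!}{(n-i)!\,(d-j)!}\cdot\frac{\int_Yy\,\mu^{n-i}\int_Zz\,\zeta^{d-j}}{\int_Z\zeta^d}.
\]
In particular, for fixed $y$ and $z$ we have $\int_Xy\,z\,\theta^a=O(\delta g^n)$, and if $i=n$ then $\int_Xy=\delta\int_Yy$.
\end{lem}

\begin{proof}
The class of $X$ in $\cA\times Z$ is $D^{g+d}$, and all the classes in question are pulled back from $B'\times Y\times Z$. Therefore
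\[
\int_Xy\,z\,\theta^a=\deg(f)\int_{B'\times Y\times Z}y\,z\,\theta^a(\theta+\mu+\zeta)^{g+d}.
\]
If $a>g$, both sides of the asserted formula vanish. Otherwise, the only monomial of $(\theta+\mu+\zeta)^{g+d}$ that contributes is $\theta^{g-a}\mu^{n-i}\zeta^{d-j}$, and its coefficient is
\[
\frac{(g+d)!}{(g-a)!\,(n-i)!\,(d-j)!}.
\]
Dividing by $\delta$ gives the result.
\end{proof}

\subsubsection{Proof of (ii)}

The conormal bundle of $X$ is $\cO(-D)^{\oplus(g+d)}$. By Lemma \ref{lem:A}(i), the total Chern class of $\Omega_X$ is
\begin{equation}\label{eq:total}
c(\Omega_X)=\Big(\sum_iq^ic_i(\cE)\Big)\cdot\frac{c(\Omega_Y)}{c(\cE)}\cdot c(\Omega_Z)\cdot\sum_m\binom{g+d+m-1}{m}D^m.
\end{equation}
The two middle factors do not depend on $e$, and the coefficient of $D^m$ in the last one is $O(g^m)$.

Substitute (\ref{eq:total}) into $P$ and expand. The terms that involve only the first factor add up to $q^nP(c(\cE))$. The number of remaining terms is bounded independently of $e$, and in each of them the first factor contributes in degree at most $n-1$. Each is thus a number of size $O(q^{n-1}g^n)$ times a monomial $y\,z\,\theta^a$, where $y$ and $z$ belong to finite sets of classes on $Y$ and $Z$ that do not depend on $e$. By Lemma \ref{lem:numbers},
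\[
P[\Omega_X]=\delta q^nP[\cE]+O(\delta q^{n-1}g^{2n}).
\]
Since $g=O(e)$ by (\ref{eq:g}), this completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Consequences}

\subsubsection{Inequalities between Chern numbers}

A vector bundle $\cE$ on a smooth projective $n$-fold defines a point $P\mapsto P[\cE]$ of the dual space $\Lambda_n^\vee$. The \emph{ray of $\cE$} is the set of non-negative multiples of this point.

\begin{thm}\label{thm:cone}
Let $A$ be an abelian variety of dimension at least $2n+1$.

(i) The following subsets of $\Lambda_n^\vee$ have the same closure: the union of the rays of the $\Omega_X$, for $X\subset A$ a smooth closed subvariety of dimension $n$; and the union of the rays of all globally generated bundles on smooth projective $n$-folds.

(ii) A polynomial $P\in\Lambda_n$ satisfies $P[\Omega_X]\ge0$ for all such $X$ if and only if it is Schur positive.
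\end{thm}

\begin{proof}
The bundle $\Omega_X$ is a quotient of the trivial bundle $\Omega_A|_X$, so the first set in (i) is contained in the second. By Theorem \ref{thm:main}, the second is contained in the closure of the first. Part (ii) follows from (i) and Lemma \ref{lem:schur}.
\end{proof}

For example, $Cc_2-c_1^2$ is not Schur positive for any constant $C$. So no inequality $c_1^2\le Cc_2$ holds for all the smooth surfaces in a given abelian fivefold.

\subsubsection{The Euler characteristic}

\begin{thm}\label{thm:chi}
(i) Let $n\ge4$, and let $Z$ be a smooth projective variety. If $\dim Z\ge2n+1$, then $Z$ contains smooth closed $n$-dimensional subvarieties $X$ with $\chi(X,\omega_X)<0$. If $\dim Z=n$, then $Z$ has finite separable covers $X$, with $X$ smooth and $\chi(X,\omega_X)<0$.

(ii) A smooth closed subvariety $X$ of an abelian variety, of dimension $n\le3$, has $\chi(X,\omega_X)\ge0$.
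\end{thm}

\begin{proof}
(i) Let $Y=\PP^4\times(\PP^1)^{n-4}$, and let $\cE$ be the direct sum of the pull-backs of $\cO(1)$ from the $n-3$ factors. From the multiplicativity of the Todd class and the expansion
\[
\frac{x}{1-\exp(-x)}=1+\frac x2+\frac{x^2}{12}-\frac{x^4}{720}+\cdots
\]
we get $\td_n[\cE]=-2^{4-n}/720<0$. By Theorem \ref{thm:main} and (\ref{eq:todd}), we have $\chi(X_e,\omega_{X_e})<0$ for all large $e$.

(ii) The polynomials $\td_1=c_1/2$, $\td_2=(c_1^2+c_2)/12$ and $\td_3=c_1c_2/24$ are Schur positive.
\end{proof}

\begin{cor}
Let $A$ be an abelian variety of dimension at least $9$. There exist a smooth fourfold $X\subset A$ and an $i\in\{1,3\}$ such that $H^i(X,\omega_X\otimes\eta)\ne0$ for every $\eta\in\mathrm{Pic}^0(A)$.
\end{cor}

\begin{proof}
Take $X$ with $\chi(X,\omega_X)<0$. Then $\chi(X,\omega_X\otimes\eta)<0$ for all $\eta$. The irreducible variety $\mathrm{Pic}^0(A)$ is therefore the union of the two closed sets on which $H^1$ and $H^3$, respectively, do not vanish. It must equal one of them.
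\end{proof}

\begin{rem}
Smooth projective varieties with ample cotangent bundle exist in every dimension and characteristic \cite{Xi}, and their smooth subvarieties inherit this property. Taking one of them as $Z$, we obtain $n$-folds with $\Omega_X$ ample and $\chi(X,\omega_X)<0$, for every $n\ge4$.
\end{rem}

\section{Threefolds of maximal Albanese dimension}

A surface of maximal Albanese dimension is not uniruled. Its minimal model therefore has $c_1^2\ge0$ and $c_2\ge0$, by the classification of surfaces and, in the case of general type, by \cite{SB}. Noether's formula then gives (\ref{eq:GL}). In view of Theorem \ref{thm:chi}, only dimension three remains.

\subsection{The foliation}

Let $A$ be the product of three copies of a supersingular elliptic curve. Its invariant vector fields have a basis $\partial_1,\partial_2,\partial_3$ with $[\partial_i,\partial_j]=0$ and $\partial_i^p=0$. Let $L$ be a very ample line bundle on $A$. Choose sections $s_1,s_2,s_3$ of $L$ whose divisors meet transversally, in a set $\Sigma$ of $\nu=L^3$ points. The twisted vector field
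\[
v=s_1^p\,\partial_1+s_2^p\,\partial_2+s_3^p\,\partial_3
\]
embeds $L^{-p}$ in the tangent sheaf of $A$, as a sub-bundle away from $\Sigma$. In a local trivialization of $L$, the functions $s_i^p$ are killed by every derivation. Hence $v^p=\sum s_i^{p^2}\partial_i^p=0$, and $v$ defines a $p$-closed foliation.

\begin{thm}\label{thm:three}
The quotient of $A$ by this foliation is birational to a smooth projective threefold $X$ of maximal Albanese dimension, with
\[
\chi(X,\omega_X)=-\frac{p(p-1)(p+2)}{12}\,L^3.
\]
\end{thm}

\subsection{Preliminaries}

\subsubsection{The singularities of the quotient}

Let $\sigma:S\to A$ be the blow-up of $\Sigma$, and $E$ the total exceptional divisor. Let $\cF$ be the saturated foliation induced by $v$ on $S$, and
\[
\pi:S\to W=S/\cF
\]
the quotient map. We denote by $\frac1p(1,-1,-1)$ the isolated toric singularity whose ring is spanned by the monomials $y_1^ay_2^by_3^c$ with $a\equiv b+c\pmod p$.

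\begin{lem}\label{lem:sing}
We have $\cF\simeq\sigma^*L^{-p}((p-1)E)$. This is a sub-bundle of the tangent bundle outside $(p^2+p+1)\nu$ points. At the image of each of them, $W$ is formally isomorphic to $\frac1p(1,-1,-1)$.
\end{lem}

\begin{proof}
At a point of $\Sigma$ the linear parts of $s_1,s_2,s_3$ are independent. The part of $v$ of lowest degree is therefore given by a bijective $p$-linear endomorphism of the tangent space. Such an endomorphism fixes a basis, so in suitable local coordinates
\[
v=\sum_{i=1}^3(x_i^p+\text{terms of order}\ge p+1)\,\frac{\partial}{\partial x_i}.
\]
Consider the chart $x_1=t$, $x_2=tu_2$, $x_3=tu_3$ of $S$; the other two are symmetric. The vector field $w=t^{1-p}v$ is regular there, and
\[
w(t)\equiv t\pmod{t^2},\qquad w(u_j)\equiv u_j^p-u_j\pmod t.
\]
Its zeros on $E$ are the points with $u_2,u_3\in\mathbb{F}_p$. Thus $w$ generates $\cF$, which proves the first assertion. Taking the three charts together, we find $\#\PP^2(\mathbb{F}_p)=p^2+p+1$ zeros on each component of $E$. At each of them the linear part of $w$ is triangular, with eigenvalues $1,-1,-1$.

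Let $R$ be the completed local ring of $S$ at such a point. As $\cF$ is $p$-closed, $w^p=aw$ for some $a\in R$. Comparing linear parts shows that $a$ has constant term $1$, and $[w,w^p]=0$ gives $w(a)=0$. Choose $b\in R$ with constant term $1$ and $b^{p-1}=a^{-1}$. Then $w(b)=0$, so $(bw)^p=b^pw^p=bw$. It follows that $bw$ is diagonalizable on the maximal ideal of $R$. We may therefore choose parameters $y_1,y_2,y_3$ that are eigenvectors, with eigenvalues $1,-1,-1$. The kernel of $w$ on $R=k[[y_1,y_2,y_3]]$ is the completed local ring of $W$, and it has the stated form.
\end{proof}

\subsubsection{Riemann--Roch}

By the lemma, the canonical divisor $K_W$ is $\mathbb{Q}$-Cartier. Write a multiple of it as a difference of two very ample divisors that avoid the singular points. Intersecting with $c_2$ of the cotangent bundle of the smooth locus defines a rational number $K_W\cdot c_2(W)$.

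\begin{lem}\label{lem:RR}
There is a projective resolution $\rho:X\to W$ such that
\[
24\,\chi(X,\cO_X)=-K_W\cdot c_2(W)+(p^2+p+1)\,\nu\,\Big(p-\frac1p\Big).
\]
\end{lem}

\begin{proof}
Fix a projective toric resolution of $\frac1p(1,-1,-1)$ which is an isomorphism away from the origin. It is the blow-up of a monomial ideal of finite colength. Blowing up the corresponding ideal at each singular point of $W$ gives $\rho$. Write $K_X=\rho^*K_W+\Delta$, with $\Delta$ exceptional. By Riemann--Roch,
\[
24\,\chi(X,\cO_X)=-K_X\cdot c_2(X)=-K_W\cdot c_2(W)-\Delta\cdot c_2(X).
\]
Each singular point contributes the same number $\epsilon$ to $-\Delta\cdot c_2(X)$, and $\epsilon$ can be computed on the toric resolution. There the discrepancies, and the degrees of $c_2$ on the compact toric divisors, depend only on the fan. So $\epsilon$ has the same value as over $\mathbb{C}$. Over $\mathbb{C}$, a terminal cyclic quotient singularity of index $p$, such as $\frac1p(1,-1,-1)$, contributes $p-1/p$, by the formula of Barlow, Kawamata and Reid \cite[(10.3)]{Re}.
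\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}

Let $X$ be as in Lemma \ref{lem:RR}. The composition
\[
X\to W\to S^{(p)}\to A^{(p)}
\]
is generically finite, so $X$ has maximal Albanese dimension. It remains to compute $K_W\cdot c_2(W)$.

Write $s=p-1$, and denote $c_1(\sigma^*L)$ again by $L$. We work modulo numerical equivalence on $S$, where
\[
L^3=E^3=\nu,\qquad L\cdot E=0,\qquad c_1(\Omega_S)=2E,\qquad c_2(\Omega_S)=0.
\]
By Lemma \ref{lem:sing}, the first Chern class of $\cF^{-1}$ is $\kappa=pL-sE$. By (\ref{eq:ek}), outside a finite set the class of $\pi^*\Omega_W$ is the restriction of
\[
\xi=[\Omega_S]+[\cF^{-p}]-[\cF^{-1}].
\]
Since $(1+p\kappa)/(1+\kappa)=1+s\kappa-s\kappa^2+\cdots$, we find
\begin{align*}
c_1(\xi)&=2E+s\kappa=spL+(2-s^2)E,\\
c_2(\xi)&=2sE\kappa-s\kappa^2=-sp^2L^2-s^2(p+1)E^2.
\end{align*}
The number $K_W\cdot c_2(W)$ is computed on surfaces that avoid the singular points, and $\pi$ has degree $p$. Hence
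\[
p\,K_W\cdot c_2(W)=c_1(\xi)\,c_2(\xi)=\big(-s^2p^3+s^2(s^2-2)(p+1)\big)\nu.
\]
Substituting in Lemma \ref{lem:RR}, we obtain
\begin{align*}
24\,\chi(X,\cO_X)&=\frac{s\nu}{p}\Big(sp^3-s(s^2-2)(p+1)+(p+1)(p^2+p+1)\Big)\\
&=\frac{s\nu}{p}\,(2p^3+4p^2)=2p(p-1)(p+2)\,\nu.
\end{align*}
As $\chi(X,\omega_X)=-\chi(X,\cO_X)$, the theorem follows. \qed

\begin{rem}
The map $X\to A^{(p)}$ is purely inseparable. We do not know whether (\ref{eq:GL}) can fail for a smooth projective threefold with a separable, generically finite map to an abelian variety. By Theorem \ref{thm:chi}(ii), it cannot fail when that map is a closed immersion.
\end{rem}

\end{document}
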